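\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\rot}{rot}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Global rigidity for Gevrey cocycles]{Gevrey quasiperiodic cocycles are almost reducible or conjugate to analytic ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

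\begin{abstract}
Avila's global theory describes every analytic one-frequency $SL(2,\R)$ cocycle through an integer, the acceleration, which is defined by complexifying the phase. Outside the analytic category, the known global rigidity theorems cover only almost every energy with zero Lyapunov exponent. We prove that, for every frequency of Roth type, every $\nu$-Gevrey cocycle with $\nu>1/2$ is either almost reducible or Gevrey conjugate to an analytic cocycle. This is false for $\nu<1/2$. The two cases are separated by a quantized acceleration. As applications we obtain, for $\nu>1/2$, the almost reducibility conjecture, the stratified smoothness of the Lyapunov exponent, and the absence of critical energies for almost every potential.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper is about quasiperiodic cocycles
\[
(\alpha,A):(x,w)\mapsto(x+\alpha,A(x)w),\qquad (x,w)\in\T\times\R^2,\quad \T=\R/\Z,
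\]
where $\alpha$ is irrational and $A:\T\to SL(2,\R)$ is smooth but need not be analytic. The main examples come from the operators
\[
(H_{V,\alpha,\theta}u)_n=u_{n+1}+u_{n-1}+V(\theta+n\alpha)u_n ,
\]
whose eigenvalue equations correspond to $A=S_{E-V}$, where
$S_v=\left(\begin{smallmatrix}v&-1\\1&0\end{smallmatrix}\right)$.

Write $(\alpha,A)^n=(n\alpha,A_n)$. The Lyapunov exponent is $L(A)=\lim\frac1n\int\ln\|A_n\|\,dx$. A cocycle is \emph{nonuniformly hyperbolic} if $L(A)>0$ and it is not uniformly hyperbolic. The conjugates of $A$ are the maps $B(\cdot+\alpha)AB^{-1}$. We call $A$ \emph{almost reducible} if a sequence of its conjugates by maps in $C^\infty(\T,PSL(2,\R))$ converges in $C^\infty$ to a constant.

\subsection{Global rigidity results for Gevrey cocycles}

For analytic $V$ and almost every $E$, the cocycle $S_{E-V}$ either has positive exponent or is analytically conjugate to rotations. This was proved by Avila--Krikorian \cite{AK06} for almost every $\alpha$ and by Avila--Fayad--Krikorian \cite{AFK} for every irrational $\alpha$. Smooth versions are due to Fayad--Krikorian \cite{FK09}, Cheng--Ge--You--Zhou \cite{CGYZ} and Argentieri--Fayad \cite{AF}. All these theorems start from an $L^2$ conjugacy to rotations. They do not describe the cocycles with positive exponent, or the exceptional energies, among which the phase transitions take place.

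In the analytic category these cases are covered by Avila's global theory \cite{A15}. For small $y$ one has
\[
L(A(\cdot+iy))=L(A)+2\pi\omega|y|
\]
with an integer $\omega\ge0$, the \emph{acceleration}. A cocycle that is not uniformly hyperbolic is \emph{subcritical} ($L=0$, $\omega=0$), \emph{critical} ($L=0$, $\omega>0$) or \emph{supercritical} ($L>0$, $\omega>0$). Subcritical cocycles are almost reducible \cite{A10,A23}; this was the almost reducibility conjecture. Moreover, a typical potential has no critical energy \cite{A15}.

The question behind \cite{CGYZ} is whether analyticity is essential for the global results. For Avila's theory even the definitions depend on it. For $0<\nu<1$ let
\[
\|f\|_{\nu,\rho}=\sum_{k\in\Z}|\hat f(k)|e^{\rho|k|^\nu},\qquad G^\nu_\rho=\{f:\|f\|_{\nu,\rho}<\infty\},\qquad G^\nu=\bigcup_{\rho>0}G^\nu_\rho .
\]
Thus $G^\nu$ is the Gevrey class of index $1/\nu$. What has been known for arbitrary cocycles in $G^\nu$ concerns large deviations and the continuity of $L$. Under arithmetic conditions, $L$ is continuous if $\nu>1/2$ \cite{K,CGYZ,W}. It can be discontinuous if $\nu<1/2$ \cite{GWYZ,LTY}; see also \cite{WY,XZ}. Almost reducibility is known near constants \cite{Ch,CCYZ}.

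Recall that $\alpha$ is of \emph{Roth type} if for every $\eps>0$ there is $c>0$ with $\|k\alpha\|_{\R/\Z}\ge c|k|^{-1-\eps}$ for all $k\neq0$. Almost every number, and every algebraic irrational, is of Roth type. Our main result has no smallness, transversality or genericity assumption.

\begin{theorem}\label{main}
Let $\alpha$ be of Roth type, $1/2<\nu<1$ and $A\in G^\nu(\T,SL(2,\R))$. Then either $A$ is almost reducible, or there is $B\in G^\nu(\T,SL(2,\R))$ such that $B(\cdot+\alpha)AB^{-1}$ is real analytic.
\end{theorem}

The alternative is decided by an integer. For $A\in G^\nu_\rho$ and small $r>0$, let $A^r$ be the Fourier truncation of $A$ at order $(\rho/32\pi r)^{1/(1-\nu)}$, divided by the square root of its determinant.

\begin{theorem}\label{quant}
Under the same assumptions there is an integer $\omega(A)\ge0$ such that, for every $m$,
\begin{equation}\label{Q}
L(A^r(\cdot+iy))=L(A)+2\pi\omega(A)|y|+O(r^m),\qquad |y|\le r\to0 .
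\end{equation}
It is invariant under $G^\nu$ conjugacy, upper semicontinuous on each $G^\nu_\rho$, and equal to Avila's acceleration if $A$ is analytic. Moreover:
\begin{enumerate}
\item if $\omega(A)=0<L(A)$, then $A$ is uniformly hyperbolic;
\item if $\omega(A)=0=L(A)$, then $A$ is almost reducible;
\item if $\omega(A)>0$, then $A$ is $G^\nu$ conjugate to an analytic cocycle.
\end{enumerate}
\end{theorem}

So Avila's three regimes make sense in $G^\nu$, and (2) is the almost reducibility conjecture in this class. By (3), critical and supercritical Gevrey cocycles have every conjugacy invariant property of their analytic counterparts. The exponent $1/2$ cannot be lowered.

\begin{theorem}\label{sharp}
Let $\alpha$ be of bounded type and $0<\nu<1/2$. Then some $A\in G^\nu(\T,SL(2,\R))$ is neither almost reducible nor $G^\nu$ conjugate to an analytic cocycle.
\end{theorem}

Fayad and Krikorian \cite{FK18} asked whether a cocycle that is not accumulated by nonuniformly hyperbolic ones must be almost reducible. In our setting the answer is yes.

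\begin{corollary}\label{stable}
In Theorem \ref{main}, let $A$ be homotopic to a constant. The following are equivalent: {\rm(i)} $\omega(A)=0$; {\rm(ii)} $A$ is almost reducible; {\rm(iii)} in no space $G^\nu_\rho$ is $A$ a limit of nonuniformly hyperbolic cocycles.
\end{corollary}

\subsection{The spectral applications}

Let $\Sigma$ be the spectrum of $H_{V,\alpha,\theta}$. It is the set of $E$ for which $S_{E-V}$ is not uniformly hyperbolic. Put $\Sigma_j=\{E\in\Sigma:\omega(S_{E-V})=j\}$. The first application holds for every potential.

\begin{theorem}\label{every}
Let $\alpha$ be of Roth type, $1/2<\nu<1$ and $V\in G^\nu(\T,\R)$.
\begin{enumerate}
\item Only finitely many $\Sigma_j$ are nonempty, and each $\bigcup_{i\ge j}\Sigma_i$ is compact. On each $\Sigma_j$ the Lyapunov exponent is locally the restriction of a $C^\infty$ function. It vanishes on $\Sigma_0$.
\item For almost every $\theta$, the spectrum of $H_{V,\alpha,\theta}$ is purely absolutely continuous on $\Sigma_0$.
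\end{enumerate}
\end{theorem}

The second holds for almost every potential, in the measure theoretic sense used in \cite{A15}. Let $(e_k)_{k\ge0}$ be the real trigonometric basis.

\begin{theorem}\label{typical}
Let $\alpha$ be of Roth type, $1/2<\nu<1$ and $V_0\in G^\nu_\rho(\T,\R)$. Let $a_k>0$ satisfy $\sum a_k\|e_k\|_{\nu,\rho}<\infty$, and let $t_k$ be independent and uniformly distributed in $[-1,1]$. Then almost surely $V=V_0+\sum a_kt_ke_k$ has no critical energy.
\end{theorem}

For such $V$, the sets $\Sigma_0=\Sigma\cap\{L=0\}$ and $\Sigma\setminus\Sigma_0$ are both compact. Hence finitely many gaps cut $\Sigma$ into pieces of two kinds. On those of the first kind the cocycle is almost reducible, and the spectrum is purely absolutely continuous for almost every phase. On the others the exponent is bounded away from zero.

\begin{remark}
We do not treat $\nu=1/2$, and we do not know the optimal arithmetic condition. Nor do we prove localization on the supercritical pieces. Klein \cite{K} proves it, for almost every frequency, when the exponent is positive at all energies.
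\end{remark}

\subsection{The structure of this paper}
Section \ref{s2} contains preliminaries. Section \ref{s3} gives estimates for analytic cocycles with nearly optimal dependence on the width of the strip. In Section \ref{s4} we construct $\omega$ and treat the case $\omega=0$. Section \ref{s5} contains the inductive step, and Section \ref{s6} the proofs of Theorems \ref{main}--\ref{sharp}. The applications are proved in Sections \ref{s7} and \ref{s8}, where we follow the strategy of \cite{A15}.

\section{Definitions and preliminaries}\label{s2}

\subsection{Quasiperiodic cocycles}
From now on $\alpha$ is a fixed number of Roth type. Let $\T_r=\{z\in\C/\Z:|\Im z|<r\}$. We write $\|\cdot\|_r$ and $\|\cdot\|_0$ for the supremum norms on $\T_r$ and $\T$. Put $F^\#(z)=\overline{F(\bar z)}$, and call a holomorphic $F$ \emph{real} if $F^\#=F$. Let $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $R_\theta=e^{2\pi\theta J}$. For a holomorphic $SL(2,\C)$ valued $P$ put
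\[
L(P,y)=L(P(\cdot+iy)),\qquad \partial_PY=Y-P^{-1}Y(\cdot+\alpha)P .
\]

The exponent is upper semicontinuous in $C^0$. Hence a cocycle whose conjugates accumulate on a constant is not nonuniformly hyperbolic: if its exponent is positive, that constant is hyperbolic.

We recall some standard facts about uniform hyperbolicity. A continuous $Q:\T\to SL(2,\C)$ is uniformly hyperbolic exactly when the operator $\phi\mapsto (Q\phi)(\cdot-\alpha)$ on $C^0(\T,\C^2)$ has no spectrum on the unit circle. Its Riesz projections are then multiplication by the projections $\Pi^s(x),\Pi^u(x)$ of the invariant splitting. We put $\Theta_Q=\Pi^u-\Pi^s$. Along holomorphic families $\Theta_Q$ is holomorphic and $L(Q)$ is pluriharmonic, and
\begin{equation}\label{der}
\frac{d}{dt}L(Q_t)=\frac12\Re\int_\T\tr(\Theta_{Q_t}Q_t^{-1}\dot Q_t)\,dx .
\end{equation}
If $P$ is holomorphic, and uniformly hyperbolic on each line of a horizontal band, then $\Theta$ is holomorphic in the band. For holomorphic $W$ the number
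\[
\lambda_P(W)=\frac12\int_\T\tr(\Theta W)(x+iy)\,dx
\]
does not depend on the line. By invariance of $\Theta$ and by \eqref{der},
\begin{equation}\label{slope}
\lambda_P(\partial_PY)=0,\qquad \frac{d}{dy}L(P,y)=\Re\, i\lambda_P(P^{-1}P').
\end{equation}
In particular $L(P,\cdot)$ is affine in the band.

We use the following results, where $\rot$ is the fibered rotation number. Theorems \ref{main} and \ref{quant} need only the first two.

\begin{itemize}
\item[(K1)] \cite{A15} The function $L(P,\cdot)$ is convex and piecewise affine with slopes in $2\pi\Z$. It is even if $P$ is real.
\item[(K2)] \cite{WM} Let $M$ be a positive definite matrix function on the boundary of a disc, or of a strip in $\C$, with $M^{\pm1}$ bounded. Then $M=B^*B$ almost everywhere, where $B^{\pm1}$ are bounded and holomorphic inside. The factor $B$ is unique up to a constant unitary matrix on the left.
\item[(K3)] \cite[Theorem 1.7]{AK15} Let $A_t\in C^0(\T,SL(2,\R))$ be $C^3$ in $t$ and monotonic, meaning that $\frac{d}{dt}\arg A_t(x)w>0$ for all $x$ and $w\ne0$. For almost every $t$ with $L(A_t)=0$, the cocycle $A_t$ is conjugate to an $SO(2)$ valued one by a measurable $B$ with $\int\|B\|^2<\infty$.
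\item[(K4)] \cite{CCYZ,CG} For some $k$, every constant in $SL(2,\R)$ has a $C^k$ neighborhood with two properties. The conjugates of any $A$ in it accumulate in $C^0$ on a constant. If also $\inf_n(1+|n|)^2\|2\rot A-n\alpha\|_{\R/\Z}>0$, then $A$ is continuously conjugate to a constant.
\item[(K5)] \cite{ABD} The rotation number is locally constant on uniformly hyperbolic cocycles. Conversely, if $A$ is homotopic to a constant and $\rot(R_\theta A)$ is constant near $\theta=0$, then $A$ is uniformly hyperbolic.
\item[(K6)] \cite{GWYZ} If $\alpha$ is of bounded type and $\nu<1/2$, then $L$ has a point of discontinuity in $G^\nu_\rho(\T,SL(2,\R))$ for some $\rho$.
\end{itemize}

\subsection{Approximations of Gevrey functions}
Put $a=\nu/(1-\nu)$, so that
\[
a>1\iff\nu>1/2 .
\]
We write $\E(r)$ for a quantity bounded by $\exp(-cr^{-a})$, for some $c>0$ and all small $r$. We write $O(r^\infty)$ for a quantity which is $O(r^m)$ for every $m$.

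An \emph{approximation} of $f$ is a uniformly bounded family of real holomorphic functions $f^r$ on $\T_{8r}$, defined for small $r$, with $\|f^r-f\|_0=\E(r)$. Approximations of cocycles are required to have determinant one. Products of approximations are approximations. By the three lines theorem, any two approximations of $f$ satisfy
\begin{equation}\label{app}
\|f^r-\tilde f^{r'}\|_{2r}=\E(r),\qquad r/2\le r'\le r .
\end{equation}
By telescoping and Cauchy's estimate, $\|f^r-f\|_{C^k}=\E(r)$ for every $k$.

As in \cite{K,CGYZ}, we approximate $f\in G^\nu_\rho$ by truncation. The truncation at order $(\rho/32\pi r)^{1/(1-\nu)}$ is bounded by $\|f\|_{\nu,\rho}$ on $\T_{16r}$ and is an approximation. For a cocycle its determinant is $1+\E(r)$ on $\T_{8r}$, so the family $A^r$ of the introduction is an approximation too. For these \emph{canonical} approximations all constants are uniform on bounded subsets of $G^\nu_\rho$.

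\section{Analytic cocycles on thin strips}\label{s3}

Fix $\Gamma\ge1$. For $0<h\le1$ let $\mathcal A(h)$ be the set of holomorphic $P:\T_{2h}\to SL(2,\C)$ with $\|P\|_{2h}\le e^\Gamma$. Constants may depend on $\alpha$, $\Gamma$ and the exponents $\eps,m$ below, but never on $h$ or $P$.

\subsection{Growth of the transfer matrices}

\begin{proposition}\label{growth}
For every $\eps>0$ there is $C$ such that, for $P\in\mathcal A(h)$, $|y|\le h$ and $n\ge0$,
\[
\sup_x\ln\|P_n(x+iy)\|\le nL(P,y)+Ch^{-1}n^\eps .
\]
\end{proposition}

No lower bound on $L$ is assumed. The proof refines the methods of Goldstein--Schlag \cite{GS} and Bourgain--Jitomirskaya \cite{BJ}. It uses the following form of the avalanche principle of \cite{GS}, proved in the Appendix.

\begin{lemma}\label{AP}
Let $A_1,\dots,A_q\in SL(2,\C)$ and $\mu\ge\max(q,100)$. If $\|A_{i+1}A_i\|\ge\mu\max(\|A_i\|,\|A_{i+1}\|)$ for all $i<q$, then
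\[
\ln\|A_q\cdots A_1\|=\ln\|A_1\|+\sum_{i<q}\big(\ln\|A_{i+1}A_i\|-\ln\|A_i\|\big)+O(1).
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{growth}]
Let $\eps<1/4$; we prove the bound with $2\eps$ in place of $\eps$. The function $u_n=\ln\|P_n\|$ is subharmonic with values in $[0,n\Gamma]$. Its mean $f_n(y)$ on the line $\Im z=y$ is convex in $y$. The bound is trivial for $n\le C/h$, so we prove it at a large time $N\ge1/h$. Put $\Delta=h^{-1}N^\eps$.

We use the following remark twice.
\begin{itemize}
\item[$(*)$] Let $v$ be subharmonic on $\T_{2h}$, $0\le v\le\Gamma N^2$, and $|\Im z|\le5h/4$. Suppose that on each horizontal line within $N^{-5}$ of $z$, $v$ exceeds its mean by at most $t$ outside a set of measure $N^{-10}$. Then $v(z)$ exceeds the mean on its own line by at most $t+1$.
\end{itemize}
To see this, average over the disc of radius $N^{-5}$ about $z$. The means are $CN^3$-Lipschitz by convexity, and the exceptional sets contribute $O(N^{-3})$.

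\smallskip
\noindent\textbf{1. Birkhoff sums.}
The $k$-th Fourier coefficient $c_k(y)$ of $u_l(\cdot+iy)$ satisfies $|c_k''-4\pi^2k^2c_k|\le f_l''$ in the sense of measures. The mass of $f_l''$ on $|y|\le7h/4$ is at most $8l\Gamma/h$. For $|y|\le3h/2$ and $k\neq 0$, solve the Dirichlet problem on $[y-h/4,y+h/4]$. The Green function is at most $1/(4\pi|k|)$, and the boundary values contribute at most $l\Gamma/\cosh(\pi kh/2)$. Hence $|c_k(y)|\le Cl/(h|k|)$.

For $q\le k<2q$ the points $k\alpha$ are $cq^{-1-\eps/100}$-separated from each other and from $0$. Summing over dyadic $q$ gives
\[
\sum_{0<|k|\le N^{30}}\frac1{|k|\,\|k\alpha\|_{\R/\Z}}\le CN^{\eps/2}.
\]
This bounds the contribution of the modes $0<|k|\le N^{30}$ to any Birkhoff sum of $u_l$. In a sum of length at most $N$, the higher modes have $L^2$ norm at most $Clh^{-1}N^{-14}$. By Chebyshev's inequality, for given $l,n\le N$ and $|y|\le3h/2$,
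\begin{equation}\label{birk}
\Big|\sum_{0\le j<n}u_l(x+iy+j\alpha)-nf_l(y)\Big|\le l\Delta/2
\end{equation}
outside a set of $x$ of measure $N^{-20}$. If $|y|\le5h/4$, then by $(*)$ the sum is at most $nf_l(y)+l\Delta$ for \emph{all} $x$.

Fix $|y|\le5h/4$ and drop it from the notation. We claim that there is $\beta\in[0,\Gamma]$ such that, outside a set of measure $N^{-10}$,
\begin{equation}\label{claim}
|u_n(x)-n\beta|\le C\Delta N^\eps\quad\text{for all }n\le N .
\end{equation}

\smallskip
\noindent\textbf{2. Choice of a scale.}
Let $M_n=\max_{j\le n}\sup_xu_j$. Fix $T=2^p$, $p\ge1$, with $20p\le T^\eps$, and put $b_k=M_{T^k}+T\Delta$. Let $k\ge0$ be the first index with $T^{k+1}>N$ or $b_{k+1}>20p\,b_k$, and write $b=b_k$. Then
\[
b\le(20p)^kb_0\le2T\Delta N^\eps,\qquad M_{T^{k+1}}\le Tb .
\]
If $T^{k+1}>N$, then \eqref{claim} holds with $\beta=0$. So assume $T^{k+1}\le N$ and $b_{k+1}>20pb$.

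For $j\le T^k$ we have $|u_l(x+j\alpha)-u_l(x)|\le2M_{T^k}$. Using Step 1 with $n=T^k$, we get for each $l\le T^{k+1}$
\begin{equation}\label{dev}
u_l\le f_l+2b\ \text{ everywhere},\qquad u_l\ge f_l-2b\ \text{ outside a set of measure }N^{-20}.
\end{equation}
Since $M_{T^{k+1}}>(20p-1)b$, some $n_0\le T^{k+1}$ has $f_{n_0}\ge(20p-3)b$. Put $n_{i+1}=\lfloor n_i/2\rfloor$. Then $f_{n_p}\le b$, so $f_{n_i}-f_{n_{i+1}}\ge16b$ for some $i<p$. As $\Gamma\le b$, the number $l=n_{i+1}$ satisfies
\[
2l\le T^{k+1},\qquad f_{2l}-f_l\ge15b .
\]

\smallskip
\noindent\textbf{3. The avalanche principle.}
By \eqref{dev}, outside a set of measure $CN^{-19}$ we have
\[
u_{2l}(x+j\alpha)\ge\max\{u_l(x+j\alpha),u_l(x+(j+l)\alpha)\}+11b,\qquad 0\le j\le N .
\]
Note that $e^{11b}\ge N$. For $n\le N$ and $0\le i<l$, apply Lemma \ref{AP} to the blocks $P_l(x+j\alpha)$ with $0\le j<n$ and $j\equiv i\bmod l$. Their product differs from $P_n(x)$ by two factors of length less than $l$. Hence
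\[
u_n(x)=\sum_{0\le j<n,\ j\equiv i}(u_{2l}-u_l)(x+j\alpha)+O(Tb).
\]
Average over $i$ and apply \eqref{birk} to $u_l$ and $u_{2l}$. This gives \eqref{claim} with $\beta=(f_{2l}-f_l)/l$.

\smallskip
\noindent\textbf{4. Conclusion.}
Integrating \eqref{claim} gives $|f_n-n\beta|\le C\Delta N^\eps$ for $n\le N$. With $2N$ in place of $N$ this yields
\[
\Big|\frac{f_N}N-\frac{f_{2N}}{2N}\Big|\le Ch^{-1}N^{2\eps-1}.
\]
Summing over $N,2N,4N,\dots$ we get $f_N\le NL+Ch^{-1}N^{2\eps}$. By \eqref{claim} and $(*)$, $u_N\le f_N+Ch^{-1}N^{2\eps}$ everywhere on the lines $|y|\le h$.
\end{proof}

\subsection{Quantitative uniform hyperbolicity}
Part (b) below is a quantitative form of Avila's theorem \cite{A15} that regular cocycles with positive exponent are uniformly hyperbolic.

\begin{proposition}\label{UH}
Fix $\eps>0$ and $m\ge1$. Let $r$ be small enough, $r\le h\le1$, $P\in\mathcal A(h)$ and $|y|\le h$. Put $K=h^{-1}r^{-\eps}$ and $\eta=r^m$.
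\begin{enumerate}
\item[(a)] $\|P_n(x+iy)\|\le e^{K+|n|(L(P,y)+\eta)}$ for all $n\in\Z$. Every $Q\in C^0(\T,SL(2,\C))$ satisfies
\[
L(Q)\le L(P,y)+\eta+e^K\|Q-P(\cdot+iy)\|_0 .
\]
\item[(b)] Suppose that $L(P,\cdot)$ is affine on $[y-\eta,y+\eta]\subset[-h,h]$ and $L(P,y)\ge\eta$. Then all $Q$ with $\|Q-P(\cdot+iy)\|_0\le e^{-K}$ are uniformly hyperbolic. On this ball $\|\Theta_Q\|_0\le e^K$, and $\Theta_Q$ and $L(Q)$ are $e^K$-Lipschitz in $Q$. On the line $\Im z=y$,
\[
\|P_n\Pi^s\|+\|P_{-n}\Pi^u\|\le e^{K-n\eta/2},\qquad n\ge0 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Write $L=L(P,y)$ and $K'=h^{-1}r^{-\eps/2}$. Then $K'=o(K)$ and $\eta^{-1}\le e^{K'}$. Given $n\ge0$, let $N=\max(2n,\lceil r^{-8m-8}\rceil)$. Let $K_N=Ch^{-1}N^{\eps'}$ be the error in Proposition \ref{growth}, with $\eps'$ small in terms of $\eps$ and $m$. Considering the two possible values of $N$, we find for small $r$
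\begin{equation}\label{KN}
2K_N+2\le K'+n\eta/10,\qquad 6K_N\le\eta N^{1/2}.
\end{equation}
This gives the first bound in (a), since $\|P_{-n}(z)\|=\|P_n(z-n\alpha)\|$. If $\delta=\|Q-P(\cdot+iy)\|_0$, expanding the product gives $\|Q_n\|\le e^K(e^{L+\eta}+e^K\delta)^n$. This proves (a).

For (b), let $s$ be the slope of $L(P,\cdot)$ and put $F(z)=e^{iNs(z-iy)-NL}P_N(z)$. Then $\|F\|\le e^{K_N}$ for $|\Im z-y|\le\eta$. The maximum $F_*$ of $\|F\|$ on the line $\Im z=y$ is at least $1$, since $f_N\ge NL$. By the three lines theorem, $\|F\|\le eF_*$ for $|\Im z-y|\le\eta/K_N$. So $\|F'\|\le eF_*K_N/\eta$ on the line.

Suppose that $\|P_n(z_0)\|\le e^{nL-2K_N}/4$ at a point $z_0$ of the line. For $0\le j\le N/2$,
\[
P_N(z_0-j\alpha)=P_{N-n-j}(z_0+n\alpha)P_n(z_0)P_j(z_0-j\alpha),
\]
so $\|F(z_0-j\alpha)\|\le1/4$. These points are $N^{-1/2}$-dense in the line, as $\alpha$ is of Roth type. By \eqref{KN}, $F_*\le1/4+F_*/2$, a contradiction. Therefore, on the whole line,
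\[
\big|\ln\|P_n\|-|n|L\big|\le K'+|n|L/10,\qquad n\in\Z .
\]

The sine of the angle between the most contracted directions of $P_n$ and $P_{n+1}$ is at most $e^\Gamma/(\|P_n\|\|P_{n+1}\|)$. So these directions converge uniformly, and a unit vector $w^s$ in the limit direction satisfies $\|P_nw^s\|\le e^{5K'-0.7nL}$. In the same way we get $w^u$ with $\|P_{-n}w^u\|\le e^{5K'-0.7nL}$. Both directions are invariant, being the only decaying ones. For $n=\lceil10K'/L\rceil$ we have $\|P_nw^u\|\ge2$, $\|P_nw^s\|\le1$ and $\|P_n\|\le e^{13K'}$. So the angle between $w^u$ and $w^s$ is at least $e^{-13K'}$. This proves the last bound of (b), with $CK'$ in place of $K$.

Summing geometric series, the resolvent of $\phi\mapsto(P(\cdot+iy)\phi)(\cdot-\alpha)$ is bounded by $e^{CK'}$ on the unit circle. Such a bound persists under perturbations of size $e^{-CK'}$, with a larger $C$. The Riesz formula gives the claims on $\Theta_Q$, and \eqref{der} gives the claim on $L$.
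\end{proof}

By (a), $L(\cdot,y)$ is continuous on $\mathcal A(h)$, which is a case of the theorem of \cite{BJ}.

\section{The acceleration of Gevrey cocycles}\label{s4}

In this section $\nu>1/2$. Fix $\eps>0$ with $1+\eps<a$. We apply Proposition \ref{UH} with $h=2r$, so that $K\le r^{-1-\eps}$. The assumption on $\nu$ enters through
\[
e^{CK}\E(r)=\E(r).
\]

\subsection{Quantization}
Let $(A^r)$ be any approximation of $A\in G^\nu(\T,SL(2,\R))$. Put $\varphi_r=L(A^r,\cdot)$, and let $2\pi\omega_r$ be the right derivative of $\varphi_r$ at $y=r$.

\begin{proposition}\label{acc}
For small $r$, $\omega_r$ equals an integer $\omega(A)$ which does not depend on $r$ or on the approximation. Formula \eqref{Q} holds, and $\varphi_r$ has slope $2\pi\omega(A)$ on $[r^2,r]$. On each $G^\nu_\rho$, $L$ is continuous and $\omega$ is upper semicontinuous. For canonical approximations the estimates are locally uniform on each level set of $\omega$.
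\end{proposition}

\begin{proof}
Let $(\tilde A^r)$ be a second approximation, possibly the same one. By \eqref{app} and Proposition \ref{UH}(a), used in both directions,
\begin{equation}\label{cmp}
\tilde\varphi_{r'}(y)=\varphi_r(y)+O(r^\infty),\qquad |y|\le r,\quad r/2\le r'\le r .
\end{equation}
In particular $\varphi_r(0)$ converges at the rate $O(r^\infty)$. The limit is at least $L(A)$ by Proposition \ref{UH}(a), and at most $L(A)$ by upper semicontinuity. So $\varphi_r(0)=L(A)+O(r^\infty)$. This is uniform on bounded sets, which recovers the continuity of $L$ proved in \cite{CGYZ}.

For $r/2\le r'\le3r/4$, convexity and \eqref{cmp} give
\[
2\pi\tilde\omega_{r'}(r-r')\le\tilde\varphi_{r'}(r)-\tilde\varphi_{r'}(r')\le2\pi\omega_r(r-r')+O(r^\infty).
\]
Since $\tilde\omega_{r'}$ and $\omega_r$ are integers, $\tilde\omega_{r'}\le\omega_r$ once $r$ is below some $r_1$. By iteration this holds for all $r'\le3r/4$. So $\omega_r$ is eventually constant, and its value $\omega$ does not depend on the approximation.

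For small $r$ we now have $\varphi_{r/2}(r)-\varphi_{r/2}(r/2)\ge\pi\omega r\ge\varphi_r(r)-\varphi_r(r/2)$. By \eqref{cmp},
\[
\varphi_r(r)-\varphi_{r/2}(r/2)=\pi\omega r+O(r^\infty).
\]
Also $\varphi_r(r)\to L(A)$, because $0\le\varphi_r(r)-\varphi_r(0)\le2\pi\omega r$. Summing over $r,r/2,\dots$ gives $\varphi_r(r)-\varphi_r(0)=2\pi\omega r+O(r^\infty)$. The slopes of $\varphi_r$ on $[0,r]$ lie in $\{0,2\pi,\dots,2\pi\omega\}$. So the slope is $2\pi\omega$ outside an initial interval of length $O(r^\infty)$, and \eqref{Q} follows.

For canonical approximations $r_1$ is uniform on bounded sets. Fix $r<r_1$ with $\omega_r(A)=\omega(A)$. Right derivatives of convex functions are upper semicontinuous under pointwise convergence. Hence, for $A'$ near $A$ and all $r'\le3r/4$,
\[
\omega(A')\le\omega_{r'}(A')\le\omega_r(A')\le\omega(A).
\]
This gives both the upper semicontinuity and the uniformity.
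\end{proof}

If $B\in G^\nu$, then $B^r(\cdot+\alpha)A^r(B^r)^{-1}$ approximates the conjugate of $A$ and has the same $\varphi_r$. So $\omega$ is a conjugacy invariant. If $A$ is analytic we may take $A^r=A$, so $\omega(A)$ is Avila's acceleration.

\subsection{Zero acceleration}

\begin{proposition}\label{zero}
Let $\omega(A)=0$. If $L(A)>0$, then $A$ is uniformly hyperbolic. If $L(A)=0$, then $A$ is almost reducible.
\end{proposition}

\begin{proof}
For small $r$, $\varphi_r$ is constant on $[-r,r]$. If $L(A)>0$, apply Proposition \ref{UH}(b) to $P=A^r$, $y=0$ and $Q=A$.

Let $L(A)=0$. We need a bound on the conjugacy as the strip shrinks, so we argue directly instead of quoting \cite{A23}. Fix $m$ and put $\eta=r^m$ and $P=A^r$. By \eqref{Q} and Proposition \ref{UH}(a), $\|P_n\|_r\le e^{K+2\eta|n|}$ for small $r$. On the lines $\Im z=\pm r$ consider the Lyapunov metric
\[
M_0(z)=\sum_{n\in\Z}e^{-6\eta|n|}P_n(z)^*P_n(z),\qquad M=M_0/\sqrt{\det M_0}.
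\]
The matrix $P^*M_0(\cdot+\alpha)P$ lies between $e^{-6\eta}M_0$ and $e^{6\eta}M_0$. Hence
\[
P^*M(\cdot+\alpha)P\le e^{12\eta}M,\qquad \|M^{\pm1}\|\le e^{3K}.
\]

By (K2), $M=B^*B$ with $B$ holomorphic on the strip $\{|\Im z|<r\}\subset\C$. We make $B$ unique by requiring $B(0)$ to be positive definite. Then $\det B=1$ and $\|B\|\le e^{2K}$, by the maximum principle. Since $M(\bar z)=\overline{M(z)}$, uniqueness gives $B^\#=B$. Since $M$ is periodic, $B(z+1)B(z)^{-1}$ is a constant unitary matrix. It is real, so it equals $R_\mu$ with $|\mu|\le1/2$.

The function $U=B(\cdot+\alpha)PB^{-1}$ is bounded and holomorphic, and $\|U\|\le e^{6\eta}$ on the boundary. So this bound holds in the whole strip. As $\det U=1$, the harmonic function $\adj U-U^*=U^{-1}-U^*$ is $O(\eta)$. Taking its $z$-derivative gives $U'=O(\eta/r)$ for $|\Im z|\le r/2$. The real matrix $U(0)$ is $O(\eta)$-close to a rotation $R_\theta$. Now $\tilde B(z)=R_{-\mu z}B(z)$ is real and periodic, and on $\T_{r/2}$
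\[
\tilde B(z+\alpha)P(z)\tilde B(z)^{-1}=R_{-\mu(z+\alpha)}U(z)R_{\mu z}=R_{\theta-\mu\alpha}+O(r^{m-1}).
\]
Since $\|A-P\|_{C^k}=\E(r)$, the map $\tilde B$ conjugates $A$ to within $O(r^{m-1-k})$ of a constant rotation in $C^k$. As $m$ and $k$ are arbitrary and $SO(2)$ is compact, $A$ is almost reducible.
\end{proof}

\section{The inductive step}\label{s5}

\subsection{Sketch of the proof}
A KAM step usually pushes an error into a constant matrix, and loses part of the strip. Here the normal form is an analytic cocycle $P$ on a strip of essentially \emph{fixed} width $2h$. The error $F$ lives on a much thinner strip $\T_r$, and we push it into $P$.

If the acceleration is positive, $P$ is uniformly hyperbolic on two bands inside $\T_r$, one on each side of the real line. On these bands $F$ is a coboundary, up to one scalar obstruction. A complex translation of $P$ removes the obstruction, again because the acceleration is not zero. We then split the solution into two Laurent parts. One part is the new conjugacy. The other shows that the remaining error extends to the wide strip.

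The construction is analogous to the straightening of polynomial-like maps by Douady and Hubbard \cite{DH}. It is combined with Moser's method of analytic approximation.

\subsection{Main iteration lemma}
In this section $0<\nu<1$ is arbitrary. Fix $\kappa\in[1/2,1)$ with $\kappa^{-a}\le3/2$.

\begin{lemma}\label{step}
Fix $\eps>0$. Let $r$ be small enough, $r\le h\le1$, $r'=\kappa r$ and $K=h^{-1}r^{-\eps}$. Let $P$ be a real holomorphic cocycle with $\|P\|_{2h+r}\le e^\Gamma$ and
\begin{equation}\label{go}
L(P,r')>L(P,0).
\end{equation}
Then every bounded real holomorphic $F:\T_r\to sl(2,\C)$ can be written on $\T_{r'}$ as $F=G+\partial_PY$, where $G$ and $Y$ are real, holomorphic and traceless, and
\[
\|Y\|_{r'}+\|G\|_{2h+r'}\le e^{CK}\|F\|_r .
\]
\end{lemma}

\begin{proof}
On $[0,h]$ the slopes of $L(P,\cdot)$ are at most $\Gamma/h$, so there are at most $\Gamma/r$ corners. With $\eta=r^3$ we can therefore find $y$ such that $[y-3\eta,y+3\eta]\subset(r',r)$ contains no corner. By \eqref{go} the slope there is at least $2\pi$. So $L(P,\cdot)\ge\eta$ on $[y-2\eta,y+2\eta]$, and Proposition \ref{UH}(b) applies on every line of the band $|\Im z-y|\le2\eta$. Powers of $1/r$ will be absorbed in $e^{CK}$.

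Put $Z=P^{-1}P'$. Then $\|Z\|_{2h+r'}\le C/r$, and $|\lambda_P(Z)|\ge2\pi$ by \eqref{slope}. Let $t=\lambda_P(F)/\lambda_P(Z)$ and $F_1=F-tZ$. On the band,
\[
F_1=g\Theta+\Pi^uF_1\Pi^s+\Pi^sF_1\Pi^u,\qquad g=\tfrac12\tr(\Theta F_1),
\]
and $g$ has mean zero. By Fourier series, $\xi-\xi(\cdot+\alpha)=g$ has a holomorphic solution on $|\Im z-y|\le\eta$, bounded by $C\eta^{-3}\sup|g|$. Write $\mathcal UX=P^{-1}X(\cdot+\alpha)P$ and put
\[
X=\xi\Theta+\sum_{n\ge0}\mathcal U^n(\Pi^uF_1\Pi^s)-\sum_{n\ge1}\mathcal U^{-n}(\Pi^sF_1\Pi^u).
\]
The $n$-th terms of the two series are bounded by $e^{2K-n\eta}\sup\|F_1\|$. Hence, for $|\Im z-y|\le\eta$,
\[
\partial_PX=F-tZ,\qquad \|X\|\le e^{CK}\|F\|_r .
\]

Split $X=X_++X_-$ into the Fourier modes $k\ge0$ and $k<0$. Then $X_+$ is holomorphic for $\Im z>y-\eta/2$, and $X_-$ for $\Im z<y+\eta/2$. Both are bounded there by $e^{CK}\|F\|_r$. Define real functions on $\T_{y+\eta/2}$ by
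\[
Y=X_-+X_-^\#,\qquad G=F-\partial_PY .
\]
For $|\Im z-y|<\eta/2$ we have
\[
G=tZ+\partial_P(X_+-X_-^\#).
\]
The right side is holomorphic for $y-\eta/2<\Im z<2h+r'$ and is bounded there by $e^{CK}\|F\|_r$. So $G$ extends to the upper half of $\T_{2h+r'}$, and by symmetry to the lower half.
\end{proof}

\subsection{The iteration}\label{iter}
Let $(A^r)$ be an approximation of $A$. Fix $c>0$ so small that, for small $r$,
\[
\|A^r-A\|_0+\|A^r-A^{\kappa r}\|_r\le e^{-2cr^{-a}}.
\]
Fix $b,\eps>0$ with $b+\eps<a$, and put $r_n=\kappa^nr_0$ and $\epsilon_n=\exp(-cr_n^{-a})$. Suppose that $\max(r_0,r_0^b)\le h\le1$ and
\begin{equation}\label{start}
A^{r_0}=P^{(0)}e^{F_0},\qquad \|P^{(0)}\|_{3h}\le e^{\Gamma-1},\qquad \|F_0\|_{r_0}\le\epsilon_0,
\end{equation}
with $P^{(0)}$ and $F_0$ real. Here $r_0$ is small in terms of $\alpha,\nu,\Gamma,b,\eps,c$ and the constants of the approximation only. Put $B^{(0)}=I$.

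Suppose that on $\T_{r_n}$ we have
\begin{equation}\label{ind}
B^{(n)}(\cdot+\alpha)A^{r_n}(B^{(n)})^{-1}=P^{(n)}e^{F_n},\qquad \|F_n\|_{r_n}\le\epsilon_n,
\end{equation}
with $\|B^{(n)}\|_{r_n}\le2$ and $\|P^{(n)}\|_{2h+r_n}\le e^\Gamma$. If $L(P^{(n)},r_{n+1})=L(P^{(n)},0)$, we stop. Otherwise we write $F_n=G+\partial_{P^{(n)}}Y$ by Lemma \ref{step}, and put
\[
B^{(n+1)}=e^YB^{(n)},\qquad P^{(n+1)}=P^{(n)}e^G .
\]
Since $K\le r_n^{-b-\eps}$, we have $e^{CK}\le\epsilon_n^{-1/10}$. Thus
\begin{equation}\label{inc}
\|B^{(n+1)}-B^{(n)}\|_{r_{n+1}}+\|P^{(n+1)}-P^{(n)}\|_{2h+r_{n+1}}\le\epsilon_n^{1/2}.
\end{equation}
As $\sum\epsilon_n^{1/2}$ is small, the bounds on $B^{(n)}$ and $P^{(n)}$ persist. The linear terms cancel, so on $\T_{r_{n+1}}$
\[
e^{Y(\cdot+\alpha)}P^{(n)}e^{F_n}e^{-Y}=P^{(n)}e^{\mathcal UY}e^{F_n}e^{-Y}=P^{(n+1)}\big(I+O(\epsilon_n^{9/5})\big).
\]
Replacing $A^{r_n}$ by $A^{r_{n+1}}$ adds an error $O(\epsilon_n^2)$. Since $\epsilon_{n+1}\ge\epsilon_n^{3/2}$, we obtain \eqref{ind} for $n+1$.

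Suppose that the iteration never stops. By \eqref{inc}, $P^{(n)}$ converges on $\T_{2h}$ to some $P^{(\infty)}$, and $B^{(n)}$ converges on $\T$ to some $B$. By \eqref{ind}, $B(\cdot+\alpha)AB^{-1}=P^{(\infty)}$. For every $n$,
\[
|\hat B(k)|\le2e^{-2\pi|k|r_n}+C\epsilon_n^{1/2}.
\]
Choosing $r_n$ comparable to $|k|^{\nu-1}$ shows that $B\in G^\nu$.

\section{Proof of Theorems \ref{main}, \ref{quant} and \ref{sharp}}\label{s6}

\subsection{Proof of Theorems \ref{quant} and \ref{main}}
After Section \ref{s4}, only part (3) of Theorem \ref{quant} remains. Let $\nu>1/2$ and $\omega(A)\ge1$. Since $a>1$, we may start the iteration with
\[
b=1,\qquad h=r_0,\qquad P^{(0)}=A^{r_0},\qquad F_0=0 .
\]
We show that it never stops if $r_0$ is small. Proposition \ref{UH}(a), applied to $P^{(n)}$, and \eqref{ind} give
\[
\varphi_{r_n}(r_{n+1})\le L(P^{(n)},r_{n+1})+O(r_n^2).
\]
The same proposition, applied to $A^{r_n}$ and $Q=B^{(n)}(\cdot+\alpha)^{-1}P^{(n)}B^{(n)}$, gives
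\[
L(P^{(n)},0)\le\varphi_{r_n}(0)+O(r_n^2).
\]
The constants do not depend on $n$ or $r_0$. By \eqref{Q},
\[
L(P^{(n)},r_{n+1})-L(P^{(n)},0)\ge2\pi r_{n+1}-O(r_n^2)>0 .
\]
So $A$ is $G^\nu$ conjugate to the analytic cocycle $P^{(\infty)}$. This proves Theorem \ref{quant}.

A smooth uniformly hyperbolic cocycle has a smooth splitting. Since $\alpha$ is Diophantine, it is smoothly conjugate to a constant. Hence Theorem \ref{main} follows. \qed

\subsection{Proof of Theorem \ref{sharp}}
We first show, for any $0<\nu<1$, that if $P$ is analytic and $A\to P$ in $G^\nu_\rho$, then $L(A)\to L(P)$. By upper semicontinuity we may assume $L(P)>0$.

Fix $h$ and $\Gamma$ with $\|P\|_{3h}\le e^{\Gamma-1}$, and take $b=a/2$. Use canonical approximations. The constant family $P$ also approximates $P$, so $\|P^r-P\|_r=\E(r)$ by \eqref{app}. Therefore, for a suitable $c$ and any small $r_0$, condition \eqref{start} holds with $P^{(0)}=P$ for all $A$ close enough to $P$. All the cocycles $P^{(n)}$ produced by the iteration are $C\epsilon_0^{1/2}$-close to $P$ on $\T_{2h}$. So their exponents tend to $L(P)$ as $r_0\to0$, uniformly in $n$ and $A$.

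If the iteration never stops, then $L(A)=L(P^{(\infty)})$. If it stops at step $n$, then $L(P^{(n)},\cdot)$ is a constant larger than $L(P)/2$ on $[-r_{n+1},r_{n+1}]$. By \eqref{ind}, $A$ has a conjugate which is $C\epsilon_n$-close to $P^{(n)}$. Proposition \ref{UH}(b) at $y=0$ then gives $|L(A)-L(P^{(n)})|\le\epsilon_n^{1/2}$. In both cases $L(A)$ is as close to $L(P)$ as we wish.

Now let $A$ be the point of discontinuity given by (K6). Conjugation by an element of $G^\nu$ is continuous on $G^\nu_\rho$ for small $\rho$. So, by what we have just shown, $A$ is not $G^\nu$ conjugate to an analytic cocycle. A point of discontinuity is nonuniformly hyperbolic, so $A$ is not almost reducible either. \qed

\section{The derivative of the Lyapunov exponent}\label{s7}

Let $\nu>1/2$ and $\omega(A)=j\ge1$. By Propositions \ref{acc} and \ref{UH}(b), $A^r$ is uniformly hyperbolic on the band $r/8\le\Im z\le3r/4$. For $W\in G^\nu(\T,sl(2,\R))$ define
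\[
\ell_A(W)=\lim_{r\to0}\Re\lambda_{A^r}(W^r).
\]
For $r/2\le r'\le r$, the line $\Im z=r/4$ lies in the bands of both $r$ and $r'$. By \eqref{app} and Proposition \ref{UH}(b), the corresponding terms differ by $\E(r)$. So the limit exists and does not depend on the approximations. By uniformity, $\ell_A$ is a bounded functional on each $G^\nu_\rho$, and $A\mapsto\ell_A(W)$ is continuous on the level set $\{\omega=j\}$ of each $G^\nu_\rho$. Using products of approximations we get, for $Y,B\in G^\nu$,
\begin{equation}\label{cov}
\ell_A(\partial_AY)=0,\qquad \ell_{B(\cdot+\alpha)AB^{-1}}(BWB^{-1})=\ell_A(W).
\end{equation}

If $A=P$ is analytic, it is uniformly hyperbolic on a band $0<\Im z<2\delta$, and $\ell_P=\Re\lambda_P$ on analytic $W$. Let $W$ be an $sl(2,\C)$ valued trigonometric polynomial. For small real $t$, the function $L(Pe^{tW},\cdot)$ has slope $2\pi j$ near $y=\delta$. By convexity and \eqref{der},
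\begin{equation}\label{low}
L(Pe^{tW})\ge L(Pe^{tW},\delta)-2\pi j\delta=L(P)+t\Re\lambda_P(W)+O(t^2).
\end{equation}

Call $W$ \emph{positive} if $W=J\Xi$ with $\Xi(x)$ symmetric and positive definite for all $x$. Positive $W$ form a convex cone, which is $C^0$ open and invariant under $W\mapsto BWB^{-1}$.

The next two lemmas correspond to steps of Avila's argument in \cite{A15}, where the second is obtained from renormalization. Theorem \ref{quant}(3) and \eqref{cov} reduce both to analytic cocycles. We give direct proofs of the exact statements we need.

\begin{lemma}\label{indef}
If $A$ is homotopic to a constant and $\omega(A)\ge1$, then $\ell_A$ takes both signs on positive $W$.
\end{lemma}

\begin{proof}
Let $A=P$ be analytic, and suppose that $\pm\ell_P\ge0$ on positive $W$. The matrix $M=\pm\Theta J$ is symmetric and holomorphic for $0<\Im z<2\delta$, with
\[
\det M=-1,\qquad PMP^T=M(\cdot+\alpha).
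\]
Write $M=\sum M_ke^{2\pi ikz}=X+iY$, with $X$ and $Y$ real. By the sign assumption, the matrices $\mu_k=(M_k+\overline{M_{-k}})/2$ are the Fourier coefficients of a positive semidefinite matrix measure $\mu$, and $\pm\ell_P(J\Xi)=\int\tr(\Xi\,d\mu)$. By \eqref{slope} this integral is unchanged when $\Xi$ is replaced by $P^T\Xi(\cdot+\alpha)P$. So the support of $\mu$ is invariant under the rotation.

The real part of $M^0=\mu_0+2\sum_{k>0}\mu_ke^{2\pi ikz}$ is the Poisson integral of $\mu$. The difference $M-M^0$ has coefficients $M_k$ for $k<0$, $i\Im M_0$ for $k=0$, and $-\overline{M_{-k}}$ for $k>0$. So it is holomorphic across $\T$ and purely imaginary on $\T$. It follows that $X(x+iy)\ge-Cy$, that $X(\cdot+iy)\to\mu$ weakly, and that $M$ has finite vertical limits almost everywhere.

We show that $\mu=0$. Let $x_0$ not be an atom of $\mu$. Then $y\|X(x+iy)\|\to0$ as $x+iy\to x_0$. The equation $\det M=-1$ reads
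\begin{equation}\label{det}
\det Y=1+\det X,\qquad \tr(X\adj Y)=0 .
\end{equation}
Since $\det X\ge-Cy\|X\|$, the matrix $Y$ is definite on a small rectangle above $x_0$. There $g=1+\tr M$ takes values in a quadrant. For a suitable sign, $|g|^{3/2}\le C\Re\,(e^{\mp i\pi/4}g)^{3/2}$. A positive harmonic function has locally bounded integrals on horizontal segments. So $X(\cdot+iy)$ is bounded in $L^{3/2}(I)$ as $y\to0$, for some open arc $I$.

The boundary values satisfy $X\ge0$ and \eqref{det}, which forces $X=0$ almost everywhere. By uniform integrability, $\mu$ vanishes on $I$. By minimality of the rotation, $\mu=0$.

Thus $M$ is holomorphic across $\T$, and on $\T$ we have $M=iY$ with $\det Y=1$. The map $(\pm Y)^{-1/2}$ conjugates $P$ analytically to a cocycle $R_{\psi(x)}$. Since $P$ is homotopic to a constant, $\psi$ is periodic. Then $L(P,y)=2\pi|\Im\int\psi(x+iy)\,dx|=0$ for small $y$, which contradicts $\omega\ge1$.
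\end{proof}

\begin{lemma}\label{L2}
If $A$ is homotopic to a constant and $\omega(A)\ge1$, then $A$ is not $L^2$ conjugate to rotations.
\end{lemma}

\begin{proof}
Let $A=P$ be analytic, and suppose that $R=B(\cdot+\alpha)PB^{-1}\in SO(2)$ with $B\in L^2$. Then $L(P)=0$ and $L(Pe^{tW})\le\int\|B\|^2\|e^{tW}-I\|$. By \eqref{low},
\[
|\lambda_P(W)|\le\int_\T\|B\|^2\|W\|\,dx
\]
for all complex trigonometric polynomials $W$. Hence the Laurent coefficients of $\Theta$ are the Fourier coefficients of some $\Theta_0\in L^1$, and $\Theta(\cdot+iy)\to\Theta_0$ in $L^1$. So $\Theta_1=B\Theta_0B^{-1}$ satisfies $\Theta_1^2=I$ and $R\Theta_1R^{-1}=\Theta_1(\cdot+\alpha)$.

If the symmetric part of $\Theta_1$ vanished, then $\Theta_1=\pm iJ$ and $\ell_P=0$, contrary to Lemma \ref{indef}. So its real or imaginary part is an invariant field of real symmetric traceless matrices, which is nonzero almost everywhere by ergodicity. Multiplying $B$ by a rotation that diagonalizes this field, we may assume $R(x)=\pm I$. Then $\Theta_1$ is constant. Put $Z=P^{-1}P'$ and $Z_0=\int BZB^{-1}dx$. By \eqref{slope}, $\frac12\tr(\Theta_1Z_0)=\lambda_P(Z)\ne0$. So $Z_0\neq0$.

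Fix a small $t>0$ and consider $\Phi_n(x)=B(x+n\alpha)P_n(x+t/n)B(x)^{-1}$. Up to sign, it is the product of the matrices $I+\frac tnBZB^{-1}+O(n^{-2}\|B\|^2)$ along $n$ points of the orbit of $x$. By the ergodic theorem, for almost every $x$,
\[
\limsup_{n\to\infty}\|\pm\Phi_n(x)-I-tZ_0\|\le Ct^2 .
\]
On the other hand,
\[
\pm\Phi_n(x)=B(x+n\alpha)B(x+n\alpha+t/n)^{-1}\,B(x+t/n)B(x)^{-1},
\]
and the right side tends to $I$ in measure. So $\|tZ_0\|\le Ct^2$, which is false for small $t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stable}]
We have proved that (i) implies (ii). By (K4), an almost reducible cocycle has a $C^k$ neighborhood without nonuniformly hyperbolic cocycles. So (ii) implies (iii).

Suppose that (i) fails. To disprove (iii) we may assume that $A=P$ is analytic. By Lemma \ref{indef} there are positive trigonometric polynomials $W_\pm$ with $\pm\ell_P(W_\pm)>0$. Then $\ell_P>0$ on the segment from $W_+$ to $-W_-$. For small $t>0$, \eqref{low} gives $L(Pe^{tW})>0$ for all $W$ in this segment.

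If all these cocycles were uniformly hyperbolic, then $Pe^{tW_+}$ and $Pe^{-tW_-}$ would have the same rotation number. For small $|\theta|$, the lifted projective action of $PR_\theta$ lies between theirs. So $\rot(R_\theta P)=\rot(PR_\theta)$ would be constant near $0$. By (K5), $P$ would be uniformly hyperbolic, contrary to $\omega(P)\ge1$. Hence one of the cocycles $Pe^{tW}$ is nonuniformly hyperbolic. Letting $t\to0$ disproves (iii).
\end{proof}

\section{Proof of Theorems \ref{every} and \ref{typical}}\label{s8}

For $v,w\in G^\nu_\rho(\T,\R)$ we have $S_{v+w}=S_ve^{wD}$ with $D=\left(\begin{smallmatrix}0&0\\-1&0\end{smallmatrix}\right)$. Write $L(v)=L(S_v)$, $\ell_v(w)=\ell_{S_v}(wD)$ and $\mathcal S_j=\{v\in G^\nu_\rho:\omega(S_v)=j\}$.

\subsection{Stratified smoothness}

\begin{proposition}\label{whit}
Let $j\ge1$, $v\in\mathcal S_j$, and let $\mathcal V\subset G^\nu_\rho(\T,\R)$ be a finite dimensional subspace. There is a $C^\infty$ function $\Lambda$ near $0\in\mathcal V$ such that $\Lambda(w)=L(v+w)$ and $d\Lambda(w)=\ell_{v+w}|_{\mathcal V}$ whenever $v+w\in\mathcal S_j$.
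\end{proposition}

\begin{proof}
Let $\mathcal Z$ be the set of $w$ in a small ball of $\mathcal V$ with $v+w\in\mathcal S_j$. Proposition \ref{acc} is uniform on $v+\mathcal Z$. With $\eps$ as in Section \ref{s4}, fix $1+\eps<b<a$. For $n\ge n_0$ large, put $r=2^{-n}$ and $\delta_n=\exp(-r^{-b})$. For $w$ in the complex $\delta_n$-neighborhood of $\mathcal Z$ let
\[
\Lambda_n(w)=L(S_{v^r+w^r},y)-2\pi jy,\qquad r/4\le y\le r/2,
\]
where $v^r,w^r$ are the truncations. By Proposition \ref{UH}(b) these cocycles are uniformly hyperbolic. Their slope in $y$ is $2\pi j$, by continuity and (K1). So $\Lambda_n$ is pluriharmonic and does not depend on $y$.

Taking $y=r/4$ at both scales, we get $\Lambda_{n+1}-\Lambda_n=\E(r)$ on the $\delta_{n+1}$-neighborhood of $\mathcal Z$. On the $\delta_{n+1}/2$-neighborhood, its derivatives of order $k$ are bounded by $C_k\delta_{n+1}^{-k}\E(r)=\E(r)$. Choose cutoffs $\chi_n$ on $\mathcal V$, supported in that neighborhood and equal to $1$ near $\mathcal Z$, with derivatives of order $k$ bounded by $C_k\delta_{n+1}^{-k}$. Then
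\[
\Lambda=\Lambda_{n_0}+\sum_{n\ge n_0}\chi_n(\Lambda_{n+1}-\Lambda_n)
\]
converges in $C^\infty$ near $0$. On $\mathcal Z$ we have $\Lambda_n\to L$ by \eqref{Q}, and $d\Lambda_n\to\ell$ by \eqref{der}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{every}]
Part (1) follows from the upper semicontinuity of $\omega$, Theorem \ref{quant}(1), and Proposition \ref{whit} with $\mathcal V$ the constants.

Let $E\in\Sigma_0$ have a rotation number satisfying the Diophantine condition in (K4). This condition is invariant under conjugacy. By Theorem \ref{quant}(2) and (K4), $S_{E-V}$ is conjugate to a constant, which must be elliptic. So all solutions of $H_{V,\alpha,\theta}u=Eu$ are bounded. The spectral measures are absolutely continuous on the set of such energies \cite{S}.

The other rotation numbers form a Lebesgue null set. The integrated density of states is continuous and equals $1-2\rot$. So the remaining energies have zero density of states measure, and hence zero spectral measure for almost every $\theta$.
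\end{proof}

\subsection{Proof of Theorem \ref{typical}}
Say that $w$ is \emph{positive at} $v$ if $wD-\partial_{S_v}Y$ is positive for some continuous $Y:\T\to sl(2,\R)$. This condition is open in $(v,w)$ and convex in $w$.

\smallskip
\noindent\textbf{1. Positive curves.}
Let $v_t$ be a smooth curve with $\dot v_0$ positive at $v_0$, and put $A_t=e^{tY(\cdot+\alpha)}S_{v_t}e^{-tY}$. Then $A_0^{-1}\dot A_0=\dot v_0D-\partial_{S_{v_0}}Y$ is positive, so $A_t$ is monotonic near $t=0$. By (K3) and Lemma \ref{L2}, if $\dot v_t$ is positive at $v_t$ for all $t$, then $S_{v_t}$ is critical only for a null set of $t$.

\smallskip
\noindent\textbf{2. Positive directions.}
Every $W\in G^\nu(\T,sl(2,\R))$ has the form $wD+\partial_{S_v}Y$ with $w,Y\in G^\nu$. Indeed, for $Y=\left(\begin{smallmatrix}p&q\\0&-p\end{smallmatrix}\right)$ the first row of $\partial_{S_v}Y$ is $(p+p(\cdot+\alpha),\,q)$. The equation $p+p(\cdot+\alpha)=W_{11}$ is solvable in $G^\nu$ because $\alpha$ is Diophantine.

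Let $\mathcal T_d$ be the space of real trigonometric polynomials of degree at most $d$, where $d\ge1$. Let $\mathcal C_{j,d}$ be the set of $v\in\mathcal S_j$ with $L(v)=0$ for which there are $w_\pm\in\mathcal T_d$, positive at $v$, with $\pm\ell_v(w_\pm)>0$. By Lemma \ref{indef}, \eqref{cov} and truncation, every critical $v$ lies in some $\mathcal C_{j,d}$ with $j\ge1$. Each $\mathcal C_{j,d}$ is relatively open in the closed set $\{L=0,\ \omega\ge j\}$, so it is an $F_\sigma$ set.

\smallskip
\noindent\textbf{3. The measure of the critical set.}
Let $v\in\mathcal C_{j,d}$, and let $\Lambda$ be given by Proposition \ref{whit} with $\mathcal V=\mathcal T_d$. Since $d\Lambda(0)\neq0$, the set $\mathcal M=v+\{\Lambda=0\}$ is, near $v$, a smooth hypersurface of $v+\mathcal T_d$. Its dimension is $2d$, and it contains all nearby points of $\mathcal C_{j,d}\cap(v+\mathcal T_d)$.

The tangent space of $\mathcal M$ at $v$ contains a convex combination of $w_\pm$. By openness, it contains a nonzero vector which is positive at $v$. So near $v$, $\mathcal M$ is smoothly foliated by curves to which Step 1 applies. By Fubini's theorem, the critical set has measure zero in $\mathcal M$ near $v$. Taking a countable cover, $\mathcal C_{j,d}$ meets every translate of $\mathcal T_d$ in a set of zero $2d$-dimensional Hausdorff measure.

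Now project along the constants. The $F_\sigma$ set
\[
\{V:E-V\in\mathcal C_{j,d}\text{ for some }E\in\R\}
\]
meets every translate of $\mathcal T_d$ in a Lebesgue null set. Conditioning on the coefficients of degree larger than $d$, we see that the random potential lies in this set with probability zero. The union over $j$ and $d$ completes the proof. \qed

\section*{Appendix: Proof of Lemma \ref{AP}}

Let $q\ge2$, $\sigma_i=\|A_i\|$ and $D_i=\operatorname{diag}(\sigma_i,\sigma_i^{-1})$. By the singular value decomposition there are unitary matrices $U_i$ with
\[
\|A_q\cdots A_1\|=\|D_qU_{q-1}\cdots U_1D_1\|,\qquad \|A_{i+1}A_i\|=\|D_{i+1}U_iD_i\| .
\]
Let $c_i=|(U_i)_{11}|$. The first entry of $D_{i+1}U_iD_i$ has modulus $c_i\sigma_i\sigma_{i+1}$, and the other entries are at most $\max(\sigma_i,\sigma_{i+1})$. Hence
\[
c_i\sigma_i\sigma_{i+1}=(1+O(1/\mu))\|A_{i+1}A_i\|,\qquad c_i\min(\sigma_i,\sigma_{i+1})\ge\mu/2 .
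\]
If $|t|\le c_i/\mu$, then $D_{i+1}U_i(1,t)=\xi\,(1,t')$ with
\[
|\xi|=(1+O(1/\mu))\,c_i\sigma_{i+1},\qquad |t'|\le\frac4{c_i\sigma_{i+1}^2}\le1 .
\]
If $i+1<q$, then $c_ic_{i+1}\sigma_{i+1}^2\ge\mu^2/4$, so $|t'|\le c_{i+1}/\mu$. Finally, $D_1(1,\pm1)=\sigma_1(1,\pm\sigma_1^{-2})$ and $\sigma_1^{-2}\le c_1/\mu$. Since $q\le\mu$, the product expands both orthogonal vectors $(1,\pm1)$ by $e^{O(1)}\sigma_1\prod_{i<q}c_i\sigma_{i+1}$. This gives the lemma. \qed

\end{document}
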